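\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Eig}{Eig}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cor}{Cor}

\begin{document}
\title[Discrete spectrum of analytic flows on the two-torus]
{Eigenvalue groups, discrete spectrum and analytic flows on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

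\begin{abstract}
We study Kolmogorov's problem on the spectra of analytic time changes of irrational linear flows on $\T^2$.

We prove that such a flow can be measurably isomorphic to a minimal linear flow on $\T^d$, for any $3\le d\le\infty$. More generally, we determine all possible eigenvalue groups up to isomorphism. Every countable torsion-free abelian group occurs together with a continuous spectral component, and it occurs with discrete spectrum if and only if it is not cyclic.

The tori $\T^d$ are obtained for every slope $\alpha$ with $\limsup_{q}q^{-1}\log(1/\|q\alpha\|)=\infty$. This condition is sharp: for any other slope, an analytic time change is either weakly mixing or isomorphic to the original linear flow.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $\alpha$ is an irrational number, $\omega=(\alpha,1)$ and $\T^2=\R^2/\Z^2$. A \emph{time change of slope $\alpha$} is the flow $T^\rho=(T^\rho_t)_{t\in\R}$ of the vector field $\omega/\rho$, where $\rho$ is a positive $C^1$ function on $\T^2$ with integral $1$. Its only invariant probability measure is $\mu_\rho=\rho(z)\dd z$. Up to coordinates and a rescaling of time, the analytic time changes are the analytic flows on $\T^2$ which preserve an analytic area form and have no fixed points or closed orbits \cite{Ko53}.

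Kolmogorov \cite{Ko53} showed that an analytic time change of Diophantine slope is conjugate to the linear flow. In his address to the 1954 International Congress \cite{Ko54} he raised the problem of describing the spectrum for the remaining slopes. He expected a dichotomy: the spectrum should be either continuous, or discrete with two independent frequencies. He also suggested that an analytic system with discrete spectrum cannot have more independent frequencies than the dimension of its phase space.

For diffeomorphisms there is no such bound. This was shown by Anosov and Katok \cite{AK} in the smooth category and by Banerjee and Kunde \cite{BK} for analytic diffeomorphisms of tori. Time changes on $\T^2$ are much less flexible, since their orbits are fixed in advance. For instance, Katok \cite{Ka} proved that sufficiently smooth ones have simple singular spectrum and are not mixing. Shklover \cite{Sh} found weakly mixing analytic time changes, and Fayad, Katok and Windsor \cite{FKW} disproved the dichotomy by constructing analytic ones with mixed spectrum. In the opposite direction, Fayad and Windsor \cite{FW} established the dichotomy for special flows whose roof functions have suitably regular Fourier coefficients.

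The work closest to ours is that of Guenais and Parreau \cite{GP}. Put
\[\beta(\alpha)=\limsup_{q\to\infty}\frac1q\log\frac1{\|q\alpha\|}.\]
When $\beta(\alpha)=\infty$, they constructed analytic time changes whose eigenvalue group is infinite cyclic. Under the stronger condition in which $1/q$ is replaced by $1/(q\log q)$, they constructed analytic time changes with infinitely many independent eigenvalues, and others which are isomorphic to a different linear flow on $\T^2$ or to a flow on a solenoid. The examples which they prove to have discrete spectrum have at most two independent frequencies. To our knowledge, it has remained open whether an analytic, or even a smooth, time change can have discrete spectrum with three or more, and which groups are eigenvalue groups.

We answer these questions. It is shown that if $\beta(\alpha)=\infty$ and $3\le d\le\infty$, then some analytic time change of slope $\alpha$ is isomorphic to a minimal linear flow on $\T^d$. The function $\rho$ can be taken entire, and such $\rho$ are dense. The same holds in the $C^\infty$ category for every Liouville slope. For a residual set of slopes, every countable torsion-free abelian group is isomorphic to the full eigenvalue group of an analytic time change without discrete spectrum, and every such group of rank at least two also occurs with discrete spectrum (see Theorem~\ref{thm:main}). Together with the solenoids of \cite{GP}, this gives the complete list of eigenvalue groups up to isomorphism (see Corollary~\ref{cor:list}).

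The arithmetic condition cannot be weakened. We prove that Kolmogorov's dichotomy holds for all analytic time changes of slope $\alpha$ whenever $\beta(\alpha)<\infty$ (see Theorem~\ref{thm:dichotomy} and Corollary~\ref{cor:sharp}).

Our flows are limits of flows conjugate to the linear one, as in the method of Anosov and Katok. Each approximating flow is identified with a linear flow on a two-dimensional subtorus $L$ of $\T^d$, and the difficulty is to keep the limiting map $\T^2\to\T^d$ injective on a set of full measure. To fill $\T^d$ one must move points as far as the gaps between the sheets of $L$, so smallness of the moves cannot give injectivity. Instead, we keep most of the displacements close to a fixed fundamental domain for $L$. A retraction onto $L$ then nearly undoes the move. The retraction is fixed before the next subtorus is chosen, and that subtorus can be made so dense that later moves hardly affect it.

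\medskip
The paper is arranged as follows. Section 2 contains the notation and two elementary lemmas. In Section 3 we construct the flows, and in Section 4 we prove the dichotomy. An estimate for oscillatory integrals is given in the Appendix.

\section{Preliminaries}

Here we fix the function spaces, the arithmetic conditions and the approximating flows.

\subsection{General notions}
We write $\T=\R/\Z$ and $e(t)=\exp(2\pi it)$. The distance from $t$ to $\Z$ is $\|t\|$, and the Euclidean length of $k\in\Z^2$ is $|k|$. Integrals over compact groups and the norm $\|\cdot\|_2$ refer to Haar probability measure. We put $\partial=\omega\cdot\nabla$. The \emph{rank} of a torsion-free abelian group is the maximal number of its rationally independent elements. The trivial group counts as cyclic.

The letter $\A$ stands either for $C^r(\T^2)$, with $r\in\{1,2,\dots,\infty\}$, or for the space $\mathcal O$ of functions on $\T^2$ which extend to entire functions on $\mathbb C^2$, with the topology of locally uniform convergence. Each of these is a Fr\'echet space which embeds continuously in $C^1(\T^2)$ and in which trigonometric polynomials are dense. Let $\A_+$ be the set of positive $\rho\in\A$ with integral $1$.

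\subsection{Eigenvalues and discrete spectrum}
A real number $\nu$ is an \emph{eigenvalue} of $T^\rho$ if some non-zero $f\in L^2(\mu_\rho)$ satisfies $f\circ T^\rho_t=e(\nu t)f$ for all $t$. By ergodicity, the eigenvalues are simple and form a countable subgroup $\Eig(\rho)$ of $\R$. The flow is \emph{weakly mixing} if $\Eig(\rho)=\{0\}$, and it has \emph{discrete spectrum} if the eigenfunctions span $L^2(\mu_\rho)$. In the latter case the Halmos--von Neumann theorem says that it is isomorphic to a minimal translation flow on the compact dual group of $\Eig(\rho)$; see \cite{CFS}. If $\Eig(\rho)$ is free of rank $d\le\infty$, this dual group is $\T^d$.

For fixed $t$, the map $T^\rho_t$ depends continuously on $\rho\in\A_+$ in the uniform topology. Hence, for $\psi\in C(\T^2)$, the correlation
\[\Cor(\rho,\psi,t)=\int_{\T^2}(\psi\circ T^\rho_t)\,\overline\psi\,\rho\dd z\]
is continuous in $\rho$.

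\subsection{Resonant sequences}
A sequence $(k_j)$ in $\Z^2$ is \emph{resonant} (for $\A$) if $k_j\ne0$ for large $j$ and
\[(k_j\cdot\omega)\,e(mk_j\cdot z)\longrightarrow0\quad\text{in }\A\text{, for every }m\in\Z.\]
Then $k_j\cdot\omega\to0$, and so $|k_j|\to\infty$. A fixed non-zero integer multiple of a resonant sequence is resonant. Taking $k_j=(q_j,-p_j)$, where $p_j/q_j$ are good approximations of $\alpha$, we see that a resonant sequence exists
\begin{itemize}
\item for $\mathcal O$, if $\beta(\alpha)=\infty$;
\item for $C^\infty$, if $\alpha$ is a Liouville number;
\item for $C^r$ with $r$ finite, if $\liminf_q q^r\|q\alpha\|=0$.
\end{itemize}
If $E$ is a finitely generated free abelian group, a sequence $(\kappa_j)$ in $\Hom(E,\Z^2)$ is called \emph{resonant} if $(\kappa_j(g))$ is resonant for every non-zero $g\in E$.

We call $\alpha$ \emph{rich} if for every prime $p$ and every $c\in\Z^2\setminus p\Z^2$ there are infinitely many primitive vectors $k\equiv c\pmod p$ with $|k\cdot\omega|<\exp(-|k|^3)$. These vectors form a resonant sequence for each of our spaces $\A$.

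\begin{lem}\label{lem:rich}
The rich numbers form a residual subset of $\R$.
\end{lem}
\begin{proof}
Fix $p$, $c$ and $R>0$. Consider the set of real $\alpha$ for which the required inequality holds with some primitive $k\equiv c\pmod p$ of length greater than $R$. This set is open, and it contains every $\alpha$ for which $k\cdot\omega=0$ with such a $k$. Choose $S\in \mathrm{SL}_2(\Z)$ with $S(1,0)\equiv c\pmod p$. The vectors $S(1+pi,p^n)$, $i\in\Z$, $n\ge1$, are primitive and congruent to $c$, and their directions are dense. So the set is dense, and Baire's theorem applies.
\end{proof}

\begin{lem}\label{lem:lift}
Let $X$ be a finite-dimensional torus and $\theta\colon X\to\T^2$ a Borel map. Then $\theta$ is a limit in measure of maps $x\mapsto v(x)\omega$, where $v$ is a real trigonometric polynomial on $X$.
\end{lem}
\begin{proof}
Since $\R\omega$ is dense in $\T^2$, the map $\theta$ is a uniform limit of maps $x\mapsto v_0(x)\omega$ with $v_0$ a real Borel function taking finitely many values. Each $v_0$ is an $L^2$ limit of real trigonometric polynomials.
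\end{proof}

\subsection{Stages}
A \emph{stage} is a triple $\sigma=(E,\iota,u)$, where $E$ is a finitely generated free abelian group, $\iota\in\Hom(E,\Z^2)$, and $u$ is a real trigonometric polynomial on $\T^2$ such that $\rho=1+\partial u$ is positive. The map
\[H(z)=z+u(z)\omega\]
is homotopic to the identity and has Jacobian $\rho$. So it is a diffeomorphism of $\T^2$ which sends $\mu_\rho$ to Haar measure. Moreover, $H(T^\rho_tz)=H(z)+t\omega$.

Let $\widehat E=\Hom(E,\T)$ be the dual torus. We attach to $\sigma$ the homomorphism
\[A\colon\T^2\to\widehat E,\qquad (Aw)(g)=\iota(g)\cdot w,\]
the subtorus $L=A(\T^2)$, the map $\Phi=A\circ H$, and the functions
\[f_g(z)=e\bigl(\Phi(z)(g)\bigr)=e\bigl(\iota(g)\cdot H(z)\bigr),\qquad g\in E.\]
Thus $f_g$ is an eigenfunction of $T^\rho$ with eigenvalue $\lambda(g)=\iota(g)\cdot\omega$. When a stage carries an index, the objects attached to it carry the same index.

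For a finite set $F\subset E$ and $x\in\widehat E$, put $|x|_F=\max_{g\in F}\|x(g)\|$, with $|x|_\emptyset=0$. The stage is \emph{$(F,\ep)$-dense} if for every $x\in\widehat E$ there is $\ell\in L$ with $|x-\ell|_F<\ep$. This property is unaffected if we change $u$, or extend $\iota$ to a larger group. If it holds with $\ep\le1/2$, then
\begin{equation}\label{eq:mean}
\int f_g\,\rho\dd z=0\qquad\text{for all }g\in F\setminus\{0\}.
\end{equation}
Indeed, some $x\in\widehat E$ has $x(g)=1/2$, and this forces $\iota(g)\ne0$.

\section{Time changes with a prescribed eigenvalue group}

We describe three operations on stages, and then combine them.

\subsection{Making the subtorus denser}
The following proposition is the main step. The essential point is that $P$ does not depend on $F'$ and $\ep'$.

\begin{prop}\label{prop:dense}
Let $\sigma=(E,\iota,u)$ be an $(F,\ep)$-dense stage and let $Q\in C(\widehat E)$. There are trigonometric polynomials $P$ and $v$ on $\widehat E$, with $v$ real, having the following property. For any resonant sequence $(\kappa_j)$ in $\Hom(E,\Z^2)$, define $B_j\colon\T^2\to\widehat E$ by $(B_jz)(g)=\kappa_j(g)\cdot z$, and put
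\[\sigma_j=(E,\ \iota+\kappa_j,\ u+v\circ B_j).\]
Then $\rho_j\to\rho$ in $\A$. Moreover, given a finite set $F'\subset E$ and $\ep'>0$, for all large $j$:
\begin{enumerate}
\item $\sigma_j$ is an $(F',\ep')$-dense stage;
\item $\|f_{j,g}-f_g\|_2<7\ep$ for all $g\in F$;
\item $\|P\circ\Phi_j-Q\circ\Phi\|_2<\ep$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1}: \textit{The choice of $P$.}
There is a Borel map $s\colon\widehat E\to\widehat E$, constant on the cosets of $L$, such that
\[s(x)\in x+L\quad\text{and}\quad|s(x)|_F<\ep\qquad\text{for all }x.\]
To obtain it, take a Borel choice $s_0(x)$ of coset representatives and a dense sequence $(\ell_i)$ in $L$. Then put $s(x)=s_0(x)-\ell_i$ for the first $i$ with $|s_0(x)-\ell_i|_F<\ep$.

Put $r(x)=x-s(x)\in L$. Since $Aw+s(x)$ lies in the coset of $x$, we have
\begin{equation}\label{eq:retract}
r\bigl(Aw+s(x)\bigr)=Aw\qquad(w\in\T^2,\ x\in\widehat E).
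\end{equation}
For fixed $x$ and Haar distributed $w$, the points $Aw+s(x)$ and $Aw+x$ have the same distribution. So $(w,x)\mapsto Aw+s(x)$ sends Haar measure on $\T^2\times\widehat E$ to Haar measure on $\widehat E$. Substituting $w=H(z)$ and using \eqref{eq:retract}, we get for every $P\in C(\widehat E)$
\[\iint\bigl|P(\Phi(z)+s(x))-Q(\Phi(z))\bigr|^2\dd z\dd x\le\frac{\|P-Q\circ r\|_2^2}{\min\rho}.\]
Fix a trigonometric polynomial $P$ for which the right side is less than $\ep^2$.

\medskip
\noindent\textbf{Step 2}: \textit{The choice of $v$.}
Take a Borel map $\theta\colon\widehat E\to\T^2$ with $A\theta(x)=-r(x)$, so that $s(x)=x+A\theta(x)$. By Lemma~\ref{lem:lift}, $s$ is a limit in measure of continuous maps
\[\xi(x)=x+A\bigl(v(x)\omega\bigr)\]
with $v$ a real trigonometric polynomial. Note that $|e(s(x)(g))-1|\le2\pi\ep$ for $g\in F$. By bounded convergence we can fix $v$ so that
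\begin{gather}
\int|e(\xi(x)(g))-1|^2\dd x<(7\ep)^2\qquad(g\in F),\label{eq:xi1}\\
\iint\bigl|P(\Phi(z)+\xi(x))-Q(\Phi(z))\bigr|^2\dd z\dd x<\ep^2.\label{eq:xi2}
\end{gather}

\medskip
\noindent\textbf{Step 3}: \textit{The new stages.}
Write $v(x)=\sum_g v_g\,e(x(g))$. Then
\[\rho_j-\rho=2\pi i\sum_{g\ne0} v_g\,(\kappa_j(g)\cdot\omega)\,e(\kappa_j(g)\cdot z)\longrightarrow0\quad\text{in }\A.\]
In particular, $\sigma_j$ is a stage for large $j$.

If $(a,g)\in\Z^2\times E$ is non-zero, then $a+\kappa_j(g)\ne0$ for large $j$. By Weyl's criterion, the distribution of $(z,B_jz)$ tends to Haar measure on $\T^2\times\widehat E$. Hence the distribution of $A_jz=Az+B_jz$ tends to Haar measure on $\widehat E$. Cover $\widehat E$ by finitely many open balls of radius $\ep'/2$ for $|\cdot|_{F'}$. For large $j$ the subtorus $L_j$ meets all of them, which gives (1).

For $g\in E$ we have
\[\Phi_j(z)(g)=\iota(g)\cdot H(z)+\kappa_j(g)\cdot z+v(B_jz)\,\iota(g)\cdot\omega+u_j(z)\,\kappa_j(g)\cdot\omega.\]
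The last term tends to $0$ uniformly, because $|u_j|\le\|u\|_\infty+\|v\|_\infty$. Therefore
\[\Phi_j(z)=\Phi(z)+\xi(B_jz)+o(1)\]
uniformly in $z$. It follows that $\|f_{j,g}-f_g\|_2^2$ and $\|P\circ\Phi_j-Q\circ\Phi\|_2^2$ tend to the left sides of \eqref{eq:xi1} and \eqref{eq:xi2}. This gives (2) and (3).
\end{proof}

\subsection{Removing unwanted eigenvalues}
The second operation hardly changes $\Phi$. It produces a time at which the flow acts on a given function like the conditional expectation with respect to $\Phi$.

\begin{prop}\label{prop:mix}
Let $\sigma=(E,\iota,u)$ be a stage, $\psi\in C(\T^2)$, $F\subset E$ a finite set and $\ep>0$. There are $Q\in C(\widehat E)$ and a real trigonometric polynomial $h$ on $\T$ with the following properties.
\begin{enumerate}
\item $\int|Q\circ\Phi|^2\rho\dd z\le\int|\psi|^2\rho\dd z$. If $\iota$ is onto, then $Q\circ\Phi=\psi$.
\item For any resonant sequence $(k_j)$, put $\sigma_j=(E,\iota,u+h(k_j\cdot z))$. Then $\rho_j\to\rho$ in $\A$. For all large $j$, $\sigma_j$ is a stage,
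\[\|f_{j,g}-f_g\|_2<\ep\quad(g\in F),\qquad\|Q\circ\Phi_j-Q\circ\Phi\|_2<\ep,\]
and there is $t\in\R$, depending on $j$, with
\[\Bigl|\Cor(\rho_j,\psi,t)-\int(Q\circ\Phi)\,\overline\psi\,\rho\dd z\Bigr|<\ep.\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $N=\ker A$. The formula
\[Q(Aw)=\int_N\psi\bigl(H^{-1}(w+n)\bigr)\dd n\]
defines a continuous function on $L$, and we extend it continuously to $\widehat E$. Jensen's inequality gives the first part of (1). If $\iota$ is onto, then $N=\{0\}$, which gives the second part.

For the moment let $h$ be arbitrary. We have $\rho_j-\rho=(k_j\cdot\omega)h'(k_j\cdot z)\to0$ in $\A$, so $\sigma_j$ is a stage for large $j$. Write $y=k_j\cdot z$. Then
\[H_j(z)=H(z)+h(y)\omega,\qquad\Phi_j(z)=\Phi(z)+A(h(y)\omega),\]
and the distribution of $(z,y)$ tends to Haar measure on $\T^2\times\T$. Hence
\begin{align}
\|f_{j,g}-f_g\|_2^2&\longrightarrow\int\bigl|e(h(y)\,\iota(g)\cdot\omega)-1\bigr|^2\dd y,\label{eq:m1}\\
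\|Q\circ\Phi_j-Q\circ\Phi\|_2^2&\longrightarrow\iint\bigl|Q(\Phi(z)+A(h(y)\omega))-Q(\Phi(z))\bigr|^2\dd z\dd y.\label{eq:m2}
\end{align}

Define $S_j\colon\T^2\to\T^2$ by
\[H_j(S_jz)=H_j(z)+\frac{k_j}{2|k_j|^2}.\]
Since $\R\omega$ is dense in $\T^2$, each $S_j$ is a uniform limit of maps $T^{\rho_j}_t$. We have $k_j\cdot H_j(z)=k_j\cdot z+o(1)$ uniformly in $z$, and so $k_j\cdot S_jz=y+\frac12+o(1)$. Consequently
\[H(S_jz)=H(z)+\bigl(h(y)-h(y+\tfrac12)\bigr)\omega+o(1)\]
uniformly in $z$. Thus $\int(\psi\circ S_j)\overline\psi\rho_j\dd z$ tends to
\begin{equation}\label{eq:m3}
\iint\psi\Bigl(H^{-1}\bigl(H(z)+h(y)\omega-h(y+\tfrac12)\omega\bigr)\Bigr)\,\overline{\psi(z)}\,\rho(z)\dd z\dd y.
\end{equation}

Choose a Borel map $\theta\colon\T\to N$ which vanishes on $[\frac12,1)$ and sends normalized Lebesgue measure on $[0,\frac12)$ to Haar measure on $N$. Then $\theta(y)-\theta(y+\frac12)$ is Haar distributed on $N$. If the map $y\mapsto h(y)\omega$ is replaced by $\theta$, the limits in \eqref{eq:m1} and \eqref{eq:m2} become $0$, and \eqref{eq:m3} becomes $\int(Q\circ\Phi)\overline\psi\rho\dd z$. By Lemma~\ref{lem:lift} and bounded convergence, we can choose $h$ so that all three are as close to these values as we wish. Taking $j$ large, and then $T_t^{\rho_j}$ close to $S_j$, we obtain (2).
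\end{proof}

\subsection{Enlarging the group}
An inclusion $E\subset E'$ of finitely generated free abelian groups is \emph{split} if $E'=E$ or $E'=E\oplus\Z g'$ for some $g'$. It is \emph{prime} if the index $[E':E]$ is a prime number.

\begin{prop}\label{prop:extend}
Assume either that $E\subset E'$ is split and a resonant sequence in $\Z^2$ exists, or that $E\subset E'$ is prime and $\alpha$ is rich. Let $\iota\in\Hom(E,\Z^2)$. Then there is a resonant sequence $(\kappa_j)$ in $\Hom(E,\Z^2)$ such that each $\iota+\kappa_j$ extends to a homomorphism $E'\to\Z^2$.

If $\iota$ is onto, and either $E$ has rank at least $3$ or the inclusion is prime, then these extensions can be taken onto.
\end{prop}

\begin{proof}
We may assume $E\ne\{0\}$. In the split case put $p=1$. In the prime case let $p$ be the index, and write $E'=E+\Z(g_0/p)$ with $g_0\in E\setminus pE$.

\medskip
\noindent\textbf{Case 1}: \textit{The inclusion is split, or $\iota$ is not bijective.}
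The kernel of $\iota$ is a direct summand of $E$. Choose a basis $g_1,\dots,g_d$ of $E$, with $g_1\in\ker\iota$ if this kernel is non-zero, and let $g_1^*,\dots,g_d^*$ be the dual basis.

In the split case put $b_0=g_1^*$ and take any resonant sequence $(k_i)$. In the prime case let $b_0$ be $g_1^*$ or one of the $g_1^*+g_l^*$, $l\ge2$, chosen so that $p\nmid b_0(g_0)$. Then take a resonant sequence with
\[\iota(g_0)+b_0(g_0)k_i\in p\Z^2\qquad\text{for all }i.\]
This prescribes the class of $k_i$ modulo $p$. A non-zero class contains a resonant sequence by richness, and the zero class contains $p$ times any resonant sequence.

Put $b_j=b_0+p\sum_{l=2}^dj^{l-1}g_l^*$. Then $b_j(g_1)=1$, and for each $g\ne0$ we have $b_j(g)\ne0$ for large $j$. Define $\kappa_j(g)=b_j(g)k_{i(j)}$. For fixed $j$, $g$ and $m$,
\[b_j(g)(k_i\cdot\omega)\,e\bigl(mb_j(g)k_i\cdot z\bigr)\longrightarrow0\quad\text{in }\A\text{ as }i\to\infty.\]
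There are countably many pairs $(g,m)$, so $(\kappa_j)$ is resonant if $i(j)$ grows fast enough.

In the split case, extend $\iota+\kappa_j$ by zero on the new generator, if there is one. In the prime case $(\iota+\kappa_j)(g_0)\in p\Z^2$, so the $\mathbb Q$-linear extension maps $E'$ into $\Z^2$. If $d\ge3$, then $g_1\in\ker\iota$ and $(\iota+\kappa_j)(g_1)=k_{i(j)}$. The image of $\iota+\kappa_j$ then contains $\kappa_j(E)$, and hence $\iota(E)$.

\medskip
\noindent\textbf{Case 2}: \textit{The inclusion is prime and $\iota$ is bijective.}
Identify $E$ with $\Z^2$ by means of $\iota$. Take distinct primitive vectors $k_j\equiv g_0\pmod p$ with $|k_j\cdot\omega|<\exp(-|k_j|^3)$. By B\'ezout's identity there are $b_j\in\Z^2$ with $b_j\cdot k_j=p-1$ and $|b_j|\le2p|k_j|$. Put $\kappa_j(g)=(b_j\cdot g)k_j$.

Fix $g\ne0$ and a primitive vector $g^\perp$ orthogonal to $g$. If $b_j\cdot g=0$, then $b_j$ is a non-zero integer multiple of $g^\perp$, so $|g^\perp\cdot k_j|\le p-1$. Since also $|k_j\cdot\omega|<1$, and $g^\perp$ and $\omega$ are linearly independent, this happens for finitely many $j$ only. Furthermore,
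\[|\kappa_j(g)|=O(|k_j|^2),\qquad|\kappa_j(g)\cdot\omega|=O\bigl(|k_j|\exp(-|k_j|^3)\bigr).\]
So $(\kappa_j)$ is resonant.

We have $(\iota+\kappa_j)(k_j)=pk_j$ and $E'=E+\Z(k_j/p)$. Thus $\iota+\kappa_j$ extends to $E'$, sending $k_j/p$ to $k_j$. The image contains $k_j$ and all the vectors $g+(b_j\cdot g)k_j$, so it is $\Z^2$.
\end{proof}

\subsection{The limiting flow}
We can now prove our main result.

\begin{thm}\label{thm:main}
Let $G$ be a countable torsion-free abelian group. Assume either that $G$ is free and there is a resonant sequence for $\A$, or that $\alpha$ is rich.
\begin{enumerate}
\item If $G$ has rank at least $2$, then for a dense set of $\rho\in\A_+$ the flow $T^\rho$ has discrete spectrum and $\Eig(\rho)\cong G$.
\item There are $\rho\in\A_+$, arbitrarily close to $1$, such that $\Eig(\rho)\cong G$ and $T^\rho$ does not have discrete spectrum.
\end{enumerate}
\end{thm}

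\begin{proof}
We treat both parts together.

\medskip
\noindent\textbf{Step 1}: \textit{The initial data.}
For (1), let $u_0$ be any real trigonometric polynomial with $\rho_0=1+\partial u_0>0$. Such $\rho_0$ are dense in $\A_+$, and their flows are conjugate to the linear one. This settles the case $G\cong\Z^2$, which we now exclude from (1). Let $E_0\subset G$ be a subgroup isomorphic to $\Z^2$ if $G$ has rank $2$, and to $\Z^3$ otherwise. If $G$ is free, take it to be generated by part of a basis. Let $\iota_0\colon E_0\to\Z^2$ be onto.

For (2), let $u_0=0$, $E_0=\{0\}$ and $\iota_0=0$.

Adjoining one element at a time and refining the extensions of finite index, we write $G$ as the union of a chain $E_0\subset E_1\subset\cdots$ of split or prime inclusions. If $G$ is free, we use split inclusions only. If $G$ has rank $2$ in part (1), then it is not finitely generated, and we use prime inclusions only.

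Enumerate $G$. Choose a sequence $(\psi_n)$ in $C(\T^2)$ every tail of which is dense in $L^2$. In the complete metric space of real functions in $\A$ with integral $1$, take an arbitrarily small closed ball $\mathcal B_0$ centred at $\rho_0$. We may assume that all its members lie between two fixed positive constants. Put $F_0=\emptyset$ and $\ep_0=1/2$.

\medskip
\noindent\textbf{Step 2}: \textit{The induction.}
Suppose that $\sigma_n=(E_n,\iota_n,u_n)$ is an $(F_n,\ep_n)$-dense stage and that $\mathcal B_n$ is a closed ball centred at $\rho_n$.

Apply Proposition~\ref{prop:mix} to $\sigma_n,\psi_n,F_n,\ep_n$. It gives a function $Q_n$, and we put $\varphi_n=Q_n\circ\Phi_n$. Taking $j$ large, we get a stage $\sigma^*=(E_n,\iota_n,u^*)$, with $\rho^*$ in the interior of $\mathcal B_n$, and a time $t_n$ such that
\begin{equation}\label{eq:cor}
\Bigl|\Cor(\rho,\psi_n,t_n)-\int\varphi_n\overline{\psi_n}\,\rho_n\dd z\Bigr|<\ep_n
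\end{equation}
holds for $\rho=\rho^*$. Let $\mathcal U\subset\mathcal B_n$ be an open neighbourhood of $\rho^*$ on which \eqref{eq:cor} holds.

The stage $\sigma^*$ is still $(F_n,\ep_n)$-dense. Apply Proposition~\ref{prop:dense} to $\sigma^*$ and $Q_n$, and write the resulting polynomial as $P_n(x)=\sum_gc_{n,g}\,e(x(g))$. Choose a finite set $F_{n+1}\subset E_n$ which contains $F_n$, all $g$ with $c_{n,g}\ne0$, and those of the first $n$ elements of $G$ which lie in $E_n$. Choose $\ep_{n+1}>0$ with
\begin{equation}\label{eq:eps}
\ep_{n+1}\le\ep_n/2,\qquad16\,\ep_{n+1}\sum_g|c_{n,g}|\le\ep_n.
\end{equation}
Use in Proposition~\ref{prop:dense} the sequence $(\kappa_j)$ which Proposition~\ref{prop:extend} gives for $\iota_n$ and $E_n\subset E_{n+1}$. Take $j$ large and extend $\iota_n+\kappa_j$ to $E_{n+1}$. We obtain an $(F_{n+1},\ep_{n+1})$-dense stage $\sigma_{n+1}$ such that $\rho_{n+1}\in\mathcal U$ and
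\begin{gather}
\|f_{n+1,g}-f_{n,g}\|_2<8\ep_n,\quad|\lambda_{n+1}(g)-\lambda_n(g)|<\ep_n\qquad(g\in F_n),\label{eq:cauchy}\\
\Bigl\|\sum_gc_{n,g}f_{n+1,g}-\varphi_n\Bigr\|_2<2\ep_n.\label{eq:approx}
\end{gather}
The bound on the eigenvalues holds because $\kappa_j(g)\cdot\omega\to0$. Let $\mathcal B_{n+1}\subset\mathcal U$ be a closed ball centred at $\rho_{n+1}$ of radius at most $\ep_n$.

In part (1), the last assertion of Proposition~\ref{prop:extend} allows us to keep every $\iota_n$ onto.

In part (2), we keep $\iota_n(E_n)$ and all frequencies of $u_n$ inside $2\Z^2$. For this we use a resonant sequence in $2\Z^2$ in Proposition~\ref{prop:mix}. We also apply Proposition~\ref{prop:extend} to $\iota_n/2$, and double the resulting homomorphisms.

\medskip
\noindent\textbf{Step 3}: \textit{The eigenfunctions.}
The functions $\rho_n$ converge in $\A$ to some $\rho\in\bigcap_n\mathcal B_n$. So $\rho\in\A_+$, and \eqref{eq:cor} holds for this $\rho$ and all $n$. Every $g\in G$ lies in $F_n$ for large $n$. By \eqref{eq:cauchy}, $\lambda_n(g)$ converges to a number $\lambda(g)$, and $f_{n,g}$ converges in $L^2$ to a function $f_g$ of modulus $1$, with
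\begin{equation}\label{eq:tail}
\|f_g-f_{n,g}\|_2\le16\ep_n\qquad(g\in F_n).
\end{equation}
Clearly $\lambda\colon G\to\R$ is a homomorphism. For $\chi\in C(\T^2)$ and $t\in\R$ we have
\[\int f_{n,g}\,(\chi\circ T^{\rho_n}_{-t})\,\rho_n\dd z=e(\lambda_n(g)t)\int f_{n,g}\,\chi\,\rho_n\dd z.\]
Letting $n\to\infty$ gives $f_g\circ T^\rho_t=e(\lambda(g)t)f_g$. If $g\ne0$, then $\int f_g\rho\dd z=0$ by \eqref{eq:mean}. So $f_g$ is not constant, and $\lambda(g)\ne0$ by ergodicity. Thus $\lambda$ embeds $G$ in $\Eig(\rho)$.

Let $\mathcal H$ be the closed linear span of the $f_g$, and put $\widetilde\varphi_n=\sum_gc_{n,g}f_g\in\mathcal H$. By \eqref{eq:eps}, \eqref{eq:approx} and \eqref{eq:tail},
\begin{equation}\label{eq:final}
\|\widetilde\varphi_n-\varphi_n\|_2\le3\ep_n.
\end{equation}

\medskip
\noindent\textbf{Step 4}: \textit{The whole spectrum.}
In part (1), each $\iota_n$ is onto, so $\varphi_n=\psi_n$. By \eqref{eq:final}, $\mathcal H=L^2(\mu_\rho)$. Hence $T^\rho$ has discrete spectrum and $\Eig(\rho)=\lambda(G)$.

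In part (2), suppose that $f$ is an eigenfunction of modulus $1$ whose eigenvalue is not in $\lambda(G)$. Then $f$ is orthogonal to $\mathcal H$ in $L^2(\mu_\rho)$. Pass to a subsequence along which $\psi_n\to f$ in $L^2$. Along it, $|\Cor(\rho,\psi_n,t_n)|\to1$. On the other hand, $\|\varphi_n\|_2$ stays bounded by Proposition~\ref{prop:mix}(1), and $\rho_n\to\rho$ uniformly. So \eqref{eq:cor} and \eqref{eq:final} give
\[\Cor(\rho,\psi_n,t_n)=\int\widetilde\varphi_n\overline f\,\rho\dd z+o(1)=o(1),\]
a contradiction. Hence $\Eig(\rho)=\lambda(G)$, and $\mathcal H$ contains all eigenfunctions. Finally, every $f_{n,g}$ is invariant under translation by $(\frac12,0)$. So is every function in $\mathcal H$, and therefore $\mathcal H\ne L^2(\mu_\rho)$.
\end{proof}

For discrete spectrum of rank one we quote Guenais and Parreau \cite[Th\'eor\`eme~4(ii) and the remark after it]{GP}: a minimal translation flow on a solenoid, that is, on the dual of a non-cyclic subgroup of $\mathbb Q$, is isomorphic after a rescaling of time to an analytic time change of some slope. This result is used only in the next corollary.

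\begin{cor}\label{cor:list}
Let $G$ be an abelian group, and consider analytic time changes of all irrational slopes.
\begin{enumerate}
\item $G$ is isomorphic to the eigenvalue group of one with discrete spectrum if and only if $G$ is countable, torsion-free and not cyclic.
\item $G$ is isomorphic to the eigenvalue group of one without discrete spectrum if and only if $G$ is countable and torsion-free.
\end{enumerate}
\end{cor}
\begin{proof}
Eigenvalue groups are countable subgroups of $\R$. If $T^\rho$ had discrete spectrum and a cyclic eigenvalue group, then $T^\rho_t$ would be the identity for some $t>0$, which is impossible for an irrational slope. The converse statements follow from Theorem~\ref{thm:main} with $\A=\mathcal O$, Lemma~\ref{lem:rich} and the result just quoted.
\end{proof}

\begin{rem}
The Hamiltonian $(z,p)\mapsto p\cdot\omega/\rho(z)+|p|^2/2$ on $\T^2\times\R^2$ leaves the torus $\{p=0\}$ invariant and induces $T^\rho$ on it. So an analytic convex Hamiltonian with two degrees of freedom can have an invariant analytic Lagrangian torus on which the motion has discrete spectrum with infinitely many independent frequencies.
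\end{rem}

Corollary~\ref{cor:list} concerns the isomorphism type of $\Eig(\rho)$. The embedding $\lambda$ is produced by the construction and is not prescribed, so we leave the following question open.

\begin{ques}
Which subgroups of $\R$ are equal to $\Eig(\rho)$ for an analytic time change with discrete spectrum?
\end{ques}

\section{Slopes for which Kolmogorov's dichotomy holds}

We now show that the condition $\beta(\alpha)=\infty$ is necessary in the analytic category. Here $\rho$ is real-analytic, but need not be entire. As in \cite{FW}, we test the eigenvalue equation at times when the linear flow is close to the identity, and use the near independence of lacunary frequencies. No assumption on the Fourier coefficients is needed, because each resonance involves only boundedly many harmonics.

\begin{thm}\label{thm:dichotomy}
If $\beta(\alpha)<\infty$, then every analytic time change of slope $\alpha$ is either weakly mixing or isomorphic to the linear flow $z\mapsto z+t\omega$.
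\end{thm}

\begin{proof}
Assume that $T^\rho$ has an eigenvalue $\nu\ne0$. Put
\[\tau(z,t)=\int_0^t\rho(z+s\omega)\dd s,\]
so that $T^\rho_{\tau(z,t)}z=z+t\omega$. It suffices to find a real $u\in L^2$ such that, for every $t$,
\begin{equation}\label{eq:cob}
\tau(z,t)=t+u(z+t\omega)-u(z)\quad\text{a.e.}
\end{equation}
Indeed, time changes with cohomologous cocycles are isomorphic; here the isomorphism is $z\mapsto z+u(z)\omega$. Below, $C$ denotes constants depending only on $\alpha$, $\rho$ and $\nu$.

\medskip
\noindent\textbf{Step 1}: \textit{The resonant part of $\rho$.}
There are $\gamma,B>0$ such that $|\widehat\rho(k)|\le Ce^{-\gamma|k|}$ and $|k\cdot\omega|\ge e^{-B|k|}$ for all $k\ne0$. Fix an integer $D\ge2B/\gamma$. List the primitive vectors with $|k\cdot\omega|<e^{-\gamma|k|/2}$ as $\pm k_1,\pm k_2,\dots$ in order of length, and put
\[K_n=|k_n|,\qquad\delta_n=k_n\cdot\omega.\]
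Every $k\ne0$ which is not of the form $mk_n$ with $|m|\le D$ satisfies $|k\cdot\omega|\ge e^{-\gamma|k|/2}$. Therefore
\[\rho=1+\partial u_0+\sum_n\delta_nh_n'(k_n\cdot z),\]
where $u_0$ is real-analytic and the $h_n$ are real trigonometric polynomials on $\T$ of mean zero and degree at most $D$, with
\begin{equation}\label{eq:lip}
\Lip(h_n)\le Ce^{-\gamma K_n}/|\delta_n|.
\end{equation}
Integrating, we get
\begin{equation}\label{eq:tau}
\tau(z,t)=t+u_0(z+t\omega)-u_0(z)+\sum_n\bigl(h_n(k_n\cdot z+t\delta_n)-h_n(k_n\cdot z)\bigr).
\end{equation}
The functions $h_n(k_n\cdot z)$ are pairwise orthogonal. So \eqref{eq:cob} will follow, with $u=u_0+\sum_nh_n(k_n\cdot z)$, once we show that $\sum_n\|h_n\|_2^2<\infty$. We may assume that the list is infinite.

Let $q_n$ be the first coordinate of $k_n$. Then
\[1\le|\det(k_n,k_{n+1})|=|q_n\delta_{n+1}-q_{n+1}\delta_n|\le K_{n+1}|\delta_n|+o(1).\]
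Absorbing finitely many terms into $u_0$, we may thus assume that for all $n$
\begin{equation}\label{eq:gap}
K_{n+1}\ge\frac1{2|\delta_n|}\ge2K_n,\qquad|q_n|\ge K_n/C.
\end{equation}
In particular, the numbers $a_n=K_ne^{-\gamma K_n}$ are summable.

\medskip
\noindent\textbf{Step 2}: \textit{The test times.}
The average of $\|h_n(\cdot+s)-h_n\|_2^2$ over $s\in[0,1]$ is $2\|h_n\|_2^2$. So there is $s_n\in[0,1]$ such that $g_n=h_n(\cdot+s_n)-h_n$ satisfies $\|g_n\|_2\ge\|h_n\|_2$. Choose $t_n\in q_n\Z$ with
\[0\le t_n\delta_n\le s_n\le t_n\delta_n+|q_n\delta_n|.\]
Modulo $\Z^2$ we have $t_n\omega=(t_n\delta_n/q_n,0)$. Hence, by \eqref{eq:gap},
\begin{equation}\label{eq:tn}
|t_n|\le2K_{n+1},\qquad\operatorname{dist}(t_n\omega,\Z^2)\le C/K_n.
\end{equation}

For $M\le M'$ put $t=t_M+\dots+t_{M'}$. In what follows, $o(1)$ refers to $M\to\infty$ and is uniform in $M'$ and $z$. By \eqref{eq:tn}, $\operatorname{dist}(t\omega,\Z^2)=o(1)$. Let $s_n'=s_n$ for $M\le n\le M'$, and $s_n'=0$ otherwise. From \eqref{eq:gap} and \eqref{eq:tn} we get
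\[\sum_{i<n}|t_i\delta_n|\le4K_n|\delta_n|,\qquad
\sum_{i>n}\|t_i\delta_n\|=\sum_{i>n}\|k_n\cdot t_i\omega\|\le\frac{CK_n}{K_{n+1}}\le CK_n|\delta_n|.\]
Thus $\|t\delta_n-s_n'\|\le CK_n|\delta_n|$ for every $n$, and \eqref{eq:lip} gives
\[\|h_n(\cdot+t\delta_n)-h_n(\cdot+s_n')\|_\infty\le Ca_n.\]
For fixed $n$ the left side is $o(1)$, since $s'_n=0$ for $M>n$ and $\|t\delta_n\|=o(1)$. Dominated convergence in \eqref{eq:tau} now yields
\begin{equation}\label{eq:sum}
\tau(z,t)=t+\sum_{n=M}^{M'}g_n(k_n\cdot z)+o(1).
\end{equation}

Take an eigenfunction $f$ of modulus $1$ for $\nu$, in a version which satisfies the eigenvalue equation for all times on an invariant set of full measure. Then
\[\int e(\nu\tau(z,t))\dd z=\int f(z+t\omega)\overline{f(z)}\dd z=1+o(1).\]
Put $\phi_n=e(\nu g_n)$ and $\Psi_n(z)=\prod_{i=M}^n\phi_i(k_i\cdot z)$. By \eqref{eq:sum},
\begin{equation}\label{eq:one}
\Bigl|\int\Psi_{M'}\dd z\Bigr|=1+o(1).
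\end{equation}

\medskip
\noindent\textbf{Step 3}: \textit{Near independence.}
If $\Psi$ is Lipschitz on $\T^2$, $\phi$ is continuous on $\T$ with $|\phi|\le1$, and $k\ne0$, then
\[\Bigl|\int\Psi(z)\phi(k\cdot z)\dd z-\int\Psi\int\phi\Bigr|\le\frac{\Lip(\Psi)}{|k|}.\]
To see this, translate $z$ by $yk/|k|^2$ in the first integral and average over $y\in[0,1]$. By \eqref{eq:lip} and \eqref{eq:gap}, $\Lip(\Psi_n)\le C\sum_{i=M}^na_iK_{i+1}$. Therefore
\[\Bigl|\int\Psi_{n+1}-\int\Psi_n\int\phi_{n+1}\Bigr|\le C\sum_{i=M}^n2^{i-n}a_i.\]
Summing over $n$, we obtain
\[\Bigl|\int\Psi_{M'}-\prod_{n=M}^{M'}\int\phi_n\Bigr|\le C\sum_{i\ge M}a_i=o(1).\]
By \eqref{eq:one}, there is $M$ such that $\prod_{n=M}^{M'}|\int\phi_n|\ge1/2$ for all $M'$. Hence
\[\sum_n\Bigl(1-\Bigl|\int e(\nu g_n)\Bigr|\Bigr)<\infty.\]
Lemma~\ref{lem:osc} gives $\sum_n\min\{1,\nu^2\|g_n\|_2^2\}<\infty$. So $\sum_n\|h_n\|_2^2<\infty$, as required.
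\end{proof}

\begin{cor}\label{cor:sharp}
For an irrational number $\alpha$, the following are equivalent:
\begin{enumerate}
\item $\beta(\alpha)=\infty$;
\item for every $3\le d\le\infty$, some analytic time change of slope $\alpha$ is isomorphic to a minimal linear flow on $\T^d$;
\item some analytic time change of slope $\alpha$ is neither weakly mixing nor isomorphic to the linear flow $z\mapsto z+t\omega$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) $\Rightarrow$ (2) is Theorem~\ref{thm:main}(1) with $\A=\mathcal O$ and $G$ free of rank $d$. (2) $\Rightarrow$ (3) follows by comparing eigenvalue groups. (3) $\Rightarrow$ (1) is Theorem~\ref{thm:dichotomy}.
\end{proof}

\begin{rem}
The implication (1) $\Rightarrow$ (3) is already in \cite{GP}. Corollary~\ref{cor:sharp} remains true for $C^\infty$ time changes if (1) is replaced by the condition that $\alpha$ is a Liouville number. This follows from Theorem~\ref{thm:main} and the fact that, for Diophantine $\alpha$, the equation $\partial u=\rho-1$ has a smooth solution.
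\end{rem}

\appendix
\section{An oscillatory integral}

We prove the elementary estimate used in Section 4.

\begin{lem}\label{lem:osc}
For every $D\ge1$ there is $c>0$ such that every real trigonometric polynomial $g$ on $\T$ of mean zero and degree at most $D$ satisfies
\[1-\Bigl|\int_\T e(g(y))\dd y\Bigr|\ge c\min\{1,\|g\|_2^2\}.\]
\end{lem}
\begin{proof}
These polynomials form a finite-dimensional space, on which all norms are equivalent. Near $0$ we have
\[\int e(g)=1-2\pi^2\|g\|_2^2+O(\|g\|_2^3),\]
which gives the estimate for small $g$. For $g\ne0$ the continuous function $e(g)$ is not constant, so $|\int e(g)|<1$. By compactness it remains to show that $\int e(g)\to0$ as $\|g\|_2\to\infty$.

Consider $g_j=R_jv_j$ with $R_j\to\infty$ and $\|v_j\|_2=1$. Passing to a subsequence, assume that $v_j\to v$. The derivative $v'$ has finitely many zeros. Remove open intervals of total length $\ep$ around them. On the remaining intervals $|v_j'|$ is bounded below for large $j$, and $v_j''$ is bounded. Integration by parts shows that these intervals contribute $O(1/R_j)$ to $\int e(g_j)$. So $\limsup_j|\int e(g_j)|\le\ep$, and $\ep$ is arbitrary.
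\end{proof}

\end{document}
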